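\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\KV}{K_0(\cV/\bfk)}
\newcommand{\KS}{K_0(\mathrm{St}/\bfk)}
\newcommand{\ZSB}{\bZ[\mathrm{SB}]}
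\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\title[Inverting the affine line]{Rational connectedness is lost by inverting
the class of the affine line: via $(\bZ/6)^2$-covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $([X]-[Y])\cdot[\bA^1]=0$ can hold in the Grothendieck ring for
smooth projective varieties $X$ and $Y$, where $Y$ is rational and $X$ is stably
birational to a variety of general type. We also find a variety with infinite
fundamental group which is L-equivalent to a rational variety, and a variety of
general type which has the class of a rational variety in the Grothendieck ring of
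stacks. A question of Kuznetsov and Shinder is answered in the negative.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\bfk$ of characteristic $0$, and all
varieties are irreducible. The Grothendieck ring $\KV$ is generated by the classes
$[X]$ of varieties, which are additive for decompositions into locally closed pieces
and multiplicative for products. Put $\bL=[\bA^1]$, and write $\cl{X}$ for the stable
birational class of a variety $X$. By \cite{LL}, there is a ring isomorphism
\begin{equation}\label{eq:LL}
 \KV/(\bL)\xrightarrow{\ \sim\ }\ZSB
\end{equation}
taking $[X]$ to $\cl{X}$ whenever $X$ is smooth and projective. The class of such a
variety therefore determines whether it is rationally connected, the birational type
of the base of its MRC fibration, and its fundamental group.

Motivic integration, and the approach of \cite{GS} to rationality problems, require
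one to pass to the localization $\cM=\KV[\bL^{-1}]$. Borisov \cite{Bor} discovered
that this loses information. After a refinement in \cite{Mar}, Ito, Miura, Okawa and
Ueda \cite{IMOU} found two non-birational Calabi--Yau 3-folds whose classes agree
after a single multiplication by $\bL$. Following \cite{KS}, smooth projective
varieties with the same class in $\cM$ are called \emph{L-equivalent}. Further pairs
were found among K3 surfaces \cite{HL,KS} and genus one fibrations \cite{SZ,LS}. All
of these pairs are Fourier--Mukai partners, and so they leave open the possibility
that the coarse birational classification survives in $\cM$. Our main result says
that it does not.

\begin{theorem}\label{th:main}
Let $V$ be a smooth projective variety. There is a smooth projective variety $Z$ of
general type, of dimension $\dim V+14$, with the following property. For all large
$N$, there are smooth projective varieties $X$ and $Y$, birational to
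$Z\times\bP^{N-\dim Z}$ and $V\times\bP^{N-\dim V}$ respectively, such that
\begin{equation}\label{eq:main}
 ([X]-[Y])\cdot\bL=0.
\end{equation}
\end{theorem}

When $V$ is a point, $Y$ is rational and the MRC fibration of $X$ has a base of
general type and dimension $14$. Hence L-equivalence preserves none of rationality,
stable rationality, unirationality and rational connectedness. The factor $\bL$ in
\eqref{eq:main} cannot be dropped, by \eqref{eq:LL}. The fundamental group is lost as
well.

\begin{theorem}\label{th:pi1}
There is a smooth projective complex variety which is L-equivalent to a rational
variety, and whose fundamental group surjects onto the infinite group
$\langle x,y,z\mid x^3=y^5=z^{11}=xyz=1\rangle$.
\end{theorem}

The projective space in Theorem~\ref{th:main} can be removed from $X$ if one
localizes a little further. The Grothendieck ring of algebraic stacks with affine
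stabilizers is
\begin{equation}
 \KS=\cM\bigl[(\bL^j-1)^{-1}\mid j\ge1\bigr]
\end{equation}
(see \cite{Eke}). It maps to the completion $\widehat{\cM}$ of $\cM$ for the dimension
filtration, in which motivic integrals take their values.

\begin{theorem}\label{th:stacks}
For every smooth projective variety $V$, there are smooth projective varieties $X$ and
$Y$ such that $X$ is of general type, $Y$ is birational to $V\times\bP^{14}$, and
$[X]=[Y]$ in $\KS$, hence also in $\widehat{\cM}$.
\end{theorem}

The proofs start from a relation found recently by Ganz \cite{Gan}, for which we
follow the account of Becerra and Lupercio \cite[Section 2]{BL}. Those papers apply it
to abelian varieties to obtain nilpotent and torsion classes. Let
$J_1\subset J\subset\ZSB$ be the images under \eqref{eq:LL} of the annihilator of $\bL$
and of the kernel of $\KV\to\cM$. Put $G=(\bZ/6)^2$. For a subgroup $H\subset G$, let
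$a_H=c_2(H)c_3(H)$, where $c_p(H)$ is $1$, $-1$ or $p$ according as the $p$-part of $H$
has order $1$, $p$ or $p^2$. Note that $a_{\{0\}}=1$ and $\sum_Ha_H=0$. The birational
form of the relation, proved in Section~\ref{sc:relations}, is
\begin{equation}\label{eq:relation}
 \sum_{H\subset G}a_H\cl{W/H}\in J_1
\end{equation}
for every variety $W$ with a faithful $G$-action.

The new geometric input for Theorems~\ref{th:main} and \ref{th:stacks} is a
$G$-variety of general type whose quotient by \emph{every} nontrivial subgroup is
birational to $V\times\bP^{14}$. For Theorem~\ref{th:pi1}, we combine a variant of
\eqref{eq:relation} with Cremona transformations defined by vector bundles on genus
one curves, and show that a power of an elliptic surface with three multiple fibers
is trivial modulo $J$. In both cases, duality and a sequence of blow-ups turn the
relation into an equality between two smooth projective varieties.

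With rationality problems for cubic hypersurfaces in mind, Kuznetsov and Shinder
asked the following.

\begin{question}[{\cite[Question 1.7]{KS}}]\label{qu:KS}
Is the kernel of $\KV\to\cM$ generated by the differences $[X]-[Y]$ of L-equivalent
smooth projective varieties?
\end{question}

Irreducibility matters here, since every class is a difference of two disjoint unions
of smooth projective varieties. The relation \eqref{eq:relation} already settles the
question.

\begin{theorem}\label{th:KS}
The ideal generated by the differences in Question~\ref{qu:KS} does not contain the
annihilator of $\bL$.
\end{theorem}

\begin{proof}
By \eqref{eq:LL}, there is a ring homomorphism $\KV\to\bZ[x]$ which sends a smooth
projective variety $X$ to $x^{h^{1,0}(X)}$. It kills the ideal, because L-equivalent
varieties have the same Hodge numbers. Let $C$ be the Fermat sextic curve with its
diagonal $G$-action. By \eqref{eq:relation}, some class annihilated by $\bL$ is sent to
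$\sum_Ha_Hx^{g(C/H)}$. This polynomial has leading term $x^{10}$, since
$g(C/H)<g(C)=10$ for $H\neq0$.
\end{proof}

We do not control the power of $\bL$ needed in Theorem~\ref{th:pi1}, and we make no
attempt to minimize dimensions. The varieties in Theorems~\ref{th:main} and
\ref{th:pi1} are uniruled, so they do not decide whether uniruledness is an invariant
of L-equivalence.

\section{The relations}\label{sc:relations}

All our elements of $J_1$ come from the following consequence of the work of Lin and
Shinder.

\begin{lemma}\label{lm:open}
Let $W_1$ and $W_2$ be dense open subsets of a variety $W$, and let $\partial_i$ be the
sum of $\cl{D}$ over the components $D$ of $W\setminus W_i$ of codimension one. If
$W_1\simeq W_2$, then $\partial_2-\partial_1\in J_1$.
\end{lemma}

\begin{proof}
A birational map $\phi$ has an invariant $c(\phi)$ in the free abelian group on
birational classes \cite[Section 2]{LS}. It is additive under composition, and for an
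open immersion it is the sum of the divisorial components of the complement. Let
$\phi$ be the birational automorphism of $W$ given by $W_1\simeq W_2$. Then the image of
$c(\phi)$ in $\ZSB$ is $\partial_2-\partial_1$.

By additivity, $c(\phi)$ does not change when $W$ is replaced by a smooth projective
model. By \cite{AKMW}, $\phi$ then factors into blow-ups ($\epsilon_i=1$) and blow-downs
($\epsilon_i=-1$) along smooth projective centers $C_i$ of codimension $m_i\ge2$.
Computing $c(\phi)$ from the factorization gives
$\partial_2-\partial_1=\sum\epsilon_i\cl{C_i}$. Comparing the classes of its two ends
gives $\bL\cdot\sum\epsilon_i[C_i\times\bP^{m_i-2}]=0$.
\end{proof}

For a prime $p$, let $\cP_p$ and $\cL_p$ be the sets of points and lines of the
projective plane over $\bF_p$. Fix distinct primes $p$ and $q$, and put
\begin{equation}
 \Omega=(\cP_p\times\cP_q)\sqcup(\cL_p\times\cL_q),\qquad
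 \Omega'=(\cP_p\times\cL_q)\sqcup(\cL_p\times\cP_q).
\end{equation}
The next lemma is Ganz's isomorphism \cite[Lemma 2.1]{BL}, written for projective
planes so that it is equivariant under a larger group.

\begin{lemma}\label{lm:lattice}
There is an isomorphism $\bZ[\Omega]\simeq\bZ[\Omega']$ which commutes with the
automorphisms of the two planes.
\end{lemma}

\begin{proof}
Let $f\colon\bZ[\cP_p]\to\bZ[\cL_p]$ send a point to the sum of the lines which miss it,
and let $s$ send each line to the sum of all points. One point is missed by $p^2$
lines, and two distinct points are both missed by $p^2-p$ lines. Hence
$f'=pf^{\mathrm t}-(p-1)s$ satisfies $f'f=p^2$, and so $ff'=p^2$. Define $g$ and $g'$
in the same way for $q$, and choose integers with $up^2+vq^2=1$. Letting each map act
on its own tensor factor, we see that
\begin{equation}
 \begin{pmatrix} g& uf'\\ f&-vg'\end{pmatrix}
 \quad\text{and}\quad
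 \begin{pmatrix} vg'& uf'\\ f&-g\end{pmatrix}
\end{equation}
are mutually inverse.
\end{proof}

\begin{proposition}\label{pr:relation}
Let a finite group $\Gamma$ act on the two planes, and faithfully on the function
field of a variety $W$. Denote stabilizers by $\Gamma_\omega$. Then
\begin{equation}
 \sum_{\omega\in\Omega/\Gamma}\cl{W/\Gamma_\omega}
 -\sum_{\omega\in\Omega'/\Gamma}\cl{W/\Gamma_\omega}\in J_1.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $W$ is affine and that $\Gamma$ acts on it regularly and freely.
Then $(W\times\bA^\Omega)/\Gamma$ and $(W\times\bA^{\Omega'})/\Gamma$ are vector bundles
of the same rank on $W/\Gamma$. After shrinking $W$ they are trivial, and we identify
them. Their open subsets $(W\times\bG_m^\Omega)/\Gamma$ and
$(W\times\bG_m^{\Omega'})/\Gamma$ are isomorphic by Lemma~\ref{lm:lattice}. The
complement of the first is a divisor with one component for each orbit $\Gamma\omega$.
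This component is birational to
$(W\times\bA^{\Omega\setminus\{\omega\}})/\Gamma_\omega$, which is a vector bundle on
$W/\Gamma_\omega$. The same applies to $\Omega'$, and Lemma~\ref{lm:open} concludes the
proof.
\end{proof}

Let $\bF_p^2$ act on the plane by translations. The points form one free orbit and
$p+1$ fixed points. The lines form one orbit for each of the $p+1$ directions, together
with the line at infinity. Hence
\begin{equation}\label{eq:orbits}
 [\cP_p]-[\cL_p]=\sum_{H\subset\bF_p^2}c_p(H)\,[\bF_p^2/H]
\end{equation}
in the Burnside ring. Since $[\Omega]-[\Omega']$ is the product of these differences
for $p$ and $q$, the case $\Gamma=\bF_2^2\times\bF_3^2$ of
Proposition~\ref{pr:relation} is \eqref{eq:relation}.

We next pass from relations to pairs of varieties. Put
$b_m=\bL+\bL^2+\dots+\bL^{m-1}$, with $b_1=0$. Blowing up a smooth center $C$ of
codimension $m$ adds $b_m[C]$ to the class of a smooth variety. Let
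$\cB_n\subset\KV$ be the subgroup generated by the classes $b_{n-\dim C}[C]$, where $C$
is smooth and projective of dimension at most $n-2$.

\begin{lemma}\label{lm:blowup}
Let $X_0$ and $Y_0$ be smooth projective $n$-folds, and let $\delta\in\cB_n$. Then there
are iterated smooth blow-ups $X\to X_0$ and $Y\to Y_0$ with
$[X]-[Y]=[X_0]-[Y_0]+\delta$.
\end{lemma}

\begin{proof}
The classes $\delta$ for which the conclusion holds for all $X_0$ and $Y_0$ form a
subgroup $\cB'$ of $\KV$. We prove $b_{n-d}[C]\in\cB'$ by induction on $d=\dim C$.

Blow up a point on each of $X_0$ and $Y_0$, which does not change $[X_0]-[Y_0]$. Now
$X_0$ contains $\bP^{n-1}$, and hence a subvariety birational to $C$. By embedded
resolution, blow-ups along smooth centers of dimension less than $d$ make its strict
transform $C'$ smooth. Then blow up $C'$. By induction, the total change of the class
is $b_{n-d}[C']$ modulo $\cB'$.

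By weak factorization, $[C']-[C]$ is a linear combination of classes $b_m[C'']$ with
$m\ge2$ and $\dim C''=d-m$. A direct computation gives
\begin{equation}
 b_{n-d}\,b_m[C'']=b_{n-d+1}[C''\times\bP^{m-1}]-b_{n-d+m}[C''],
\end{equation}
and both terms on the right lie in $\cB'$ by induction. We have thus changed the
difference by $b_{n-d}[C]+\gamma$ with $\gamma\in\cB'$, and further blow-ups change it
by $-\gamma$.
\end{proof}

Bittner \cite{Bit} constructed a ring involution $\bD$ of $\cM$ such that
$\bD\bL=\bL^{-1}$ and $\bD[A]=\bL^{-\dim A}[A]$ for smooth projective $A$. We use it to
put the error terms of a relation into $\cB_n$. A systematic treatment of this
symmetry can be found in \cite{Bur}.

\begin{proposition}\label{pr:realization}
Let $X_0$ and $Y_0$ be smooth projective varieties of dimensions $x$ and $y$. Suppose
that $\alpha\in\KV$ vanishes in $\cM$ and has image $\cl{X_0}-\cl{Y_0}$ in $\ZSB$. Then
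for all large $N$, there are iterated smooth blow-ups $X$ of $X_0\times\bP^{N-x}$ and
$Y$ of $Y_0\times\bP^{N-y}$ with $[X]-[Y]=\alpha$.
\end{proposition}

\begin{proof}
By \eqref{eq:LL}, we can write $\alpha=[X_0]-[Y_0]+\sum\epsilon_i\bL[A_i]$, where
$\epsilon_i=\pm1$ and $A_i$ is smooth and projective of dimension $d_i$. The class
\begin{equation}
 \alpha_N=\bL^{N-x}[X_0]-\bL^{N-y}[Y_0]+\sum\epsilon_i\bL^{N-d_i-1}[A_i]
\end{equation}
maps to $\bL^N\bD\alpha=0$ in $\cM$. Since $\alpha_{N+1}=\bL\alpha_N$, it vanishes in
$\KV$ for large $N$. Expand $\alpha=\alpha+\alpha_N$ using
\begin{equation}
 1+\bL^m=[\bP^m]-b_m,\qquad \bL+\bL^{m-1}=2b_m-b_{m-1}[\bP^1].
\end{equation}
This gives $\alpha\in[X_0\times\bP^{N-x}]-[Y_0\times\bP^{N-y}]+\cB_N$, and
Lemma~\ref{lm:blowup} applies.
\end{proof}

Finally we recall symmetric powers. Over any field $F$ of characteristic $0$, the
series $\sigma_t([W])=\sum_m[\Sym^mW]t^m$ for quasi-projective $W$ extends to a map
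$\sigma_t\colon K_0(\cV/F)\to1+tK_0(\cV/F)[[t]]$ with
\begin{equation}\label{eq:sigma}
 \sigma_t(\alpha+\beta)=\sigma_t(\alpha)\sigma_t(\beta),\qquad
 \sigma_t(\bL\alpha)=\sigma_{\bL t}(\alpha)
\end{equation}
(see \cite[Lemma 4.4]{Got} and \cite[Chapter 7]{CNS}).

\section{The example of general type}

The group $G$ has seven subgroups of prime order. They are generated by the elements
$(\lambda_i,\mu_i)$, $1\le i\le7$, in the list
\begin{equation}
 (3,0),\ (0,3),\ (3,3),\ (2,0),\ (0,2),\ (2,2),\ (2,4).
\end{equation}
We give each of them its own projective plane. Abelian covers of a product with one
factor for each subgroup of prime order also appear in \cite[Section 4]{DJL}, where
the factors are elliptic curves.

Put $B=V\times(\bP^2)^7$, and let $(u_i,v_i)$ be affine coordinates on the $i$-th plane.
Let $\Delta\subset B$ be the union of the preimages of the $21$ coordinate lines,
including the lines at infinity $\ell_i$. Choose an integer $e\ge7$ and a very ample
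divisor $M$ on $V$ such that $K_V+M$ is ample. If $V$ is a point, take $M=0$. Let
$D_i\subset B$ be the pullback of a general member of $|6M+e\ell_i|$ on the product of
$V$ and the $i$-th plane, and put $D=\sum D_i$. By Bertini's theorem, $D+\Delta$ has
simple normal crossings. Choose $h_i\in\bfk(V)(u_i,v_i)$ with divisor
$D_i-6M-e\ell_i$, and set
\begin{equation}\label{eq:Z}
 f=\prod_{i=1}^7u_ih_i^{\lambda_i},\qquad
 g=\prod_{i=1}^7v_ih_i^{\mu_i},\qquad
 \bfk(Z)=\bfk(B)\bigl(f^{1/6},g^{1/6}\bigr).
\end{equation}
Here $Z$ is a smooth projective model of this field with a morphism
$\pi\colon Z\to B$. The valuations along $u_1=0$ and $v_1=0$ show that $f$ and $g$ are
independent modulo sixth powers. Hence $\bfk(Z)/\bfk(B)$ is Galois with group $G$, where
$(\lambda,\mu)$ multiplies $f^{1/6}$ and $g^{1/6}$ by $\zeta^\lambda$ and $\zeta^\mu$
for a fixed primitive sixth root of unity $\zeta$.

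\begin{lemma}\label{lm:quotients}
For every subgroup $H\neq0$ of $G$, the quotient $Z/H$ is birational to
$V\times\bP^{14}$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\bZ^2$ consist of those $(x,y)$ such that $6$ divides
$\lambda x+\mu y$ for all $(\lambda,\mu)\in H$. By Kummer theory, $\bfk(Z)^H$ is obtained
from $\bfk(B)$ by adjoining the sixth roots of $f^xg^y$ for $(x,y)\in\Lambda$.

Choose $i$ with $(\lambda_i,\mu_i)\in H$. Put $F_i=\bfk(V)(u_j,v_j\mid j\ne i)$ and
\begin{equation}
 u=u_i\prod_{j\neq i}u_jh_j^{\lambda_j},\qquad v=v_i\prod_{j\neq i}v_jh_j^{\mu_j}.
\end{equation}
Since $h_j\in F_i$ for $j\ne i$, we have $\bfk(B)=F_i(u,v)$. Moreover
$f^xg^y=u^xv^yh_i^{\lambda_ix+\mu_iy}$, and the last factor is a sixth power when
$(x,y)\in\Lambda$. Therefore $\bfk(Z)^H$ is the function field of the split torus over
$F_i$ with character lattice $\frac16\Lambda\supset\bZ^2$. This field is purely
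transcendental of degree $2$ over $F_i$.
\end{proof}

\begin{proposition}\label{pr:general_type}
The variety $Z$ is of general type.
\end{proposition}

\begin{proof}
The divisor $K_B+\frac12D\sim_{\mathbb Q}K_V+21M+\sum(\frac e2-3)\ell_i$ is ample. It
is therefore enough to show that the ramification divisor $R=K_Z-\pi^*K_B$ satisfies
$R\ge\frac12\pi^*D$.

Let $E$ be a prime divisor on $Z$, and put $w=\ord_E\pi^*D$ and
$w'=\ord_E\pi^*\Delta$. If $w=0$, there is nothing to prove since $R$ is effective. A
top form with logarithmic poles along $D+\Delta$ pulls back to a form with at most a
simple pole along $E$, so that
\begin{equation}
 \ord_ER\ge w+w'-1.
\end{equation}
The right hand side is at least $w/2$ as soon as $w+w'\ge2$.

The remaining case is $w=1$ and $w'=0$. Then all $u_j$ and $v_j$ are units along $E$,
and $E$ occurs in exactly one $\pi^*D_i$, with multiplicity one. It follows that
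$(\ord_Ef,\ord_Eg)\equiv(\lambda_i,\mu_i)\not\equiv(0,0)$ modulo $6$. This cannot
happen, as $f$ and $g$ are sixth powers in $\bfk(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply \eqref{eq:relation} to $Z$. By Lemma~\ref{lm:quotients} and
$\sum_{H\ne0}a_H=-1$, there is a class $\alpha$ with $\bL\alpha=0$ whose image in $\ZSB$
is $\cl{Z}-\cl{V}$. Proposition~\ref{pr:realization} writes $\alpha$ as $[X]-[Y]$, and
$Z$ is of general type by Proposition~\ref{pr:general_type}.
\end{proof}

\begin{remark}
Let $V$ be a point. The volume of $Z$ tends to infinity with $e$, so the varieties $Z$
do not form a birationally bounded family. Since $|\Omega|=182$ for $(p,q)=(2,3)$, the
proof of Proposition~\ref{pr:relation} gives a Cremona transformation $\phi$ of
$\bP^{196}$ with
\[
 c(\phi)=[Z\times\bP^{181}]-[\bP^{195}].
\]
This is in contrast with $\bP^4$, where the image of $c$ is conjectured to be generated
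by differences of Fourier--Mukai partners \cite[Section 1.3]{LS2}.
\end{remark}

For Theorem~\ref{th:stacks} we need the exact form of Ganz's relation
\cite[Proposition 2.3]{BL}. There is a monic polynomial $P\in\bZ[t]$ with $P(0)=1$ such
that, for every Galois extension $F'/F$ of fields of characteristic $0$ with group $G$,
\begin{equation}\label{eq:Ganz}
 \bL\,P(\bL)\,\theta_F=0\ \text{ in }K_0(\cV/F),\qquad
 \theta_F=\sum_Ha_H[\Spec F'^H].
\end{equation}

\begin{lemma}\label{lm:Adams}
The class $\theta_F$ is annihilated by a product of factors of the form $\bL$ and
$\bL^j-1$ with $j\ge1$.
\end{lemma}

\begin{proof}
Define additive operations $\psi^m$ by
$t\frac{d}{dt}\log\sigma_t=\sum_{m\ge1}\psi^mt^m$. By \eqref{eq:sigma}, we have
$\psi^m(\bL\alpha)=\bL^m\psi^m(\alpha)$. The same operations are defined on the Burnside
ring of $G$, and they commute with its homomorphism to $K_0(\cV/F)$ given by
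$G/H\mapsto\Spec F'^H$.

Let $S$ be a finite $G$-set. Counting $H$-fixed points sends $\sigma_t(S)$ to
$\prod_O(1-t^{|O|})^{-1}$, where $O$ runs over the $H$-orbits in $S$. It therefore sends
$\psi^m(S)$ to the sum of those $|O|$ which divide $m$. If $m$ is prime to $6$, this is
$|S^H|$. The fixed point counts determine an element of the Burnside ring, so
$\psi^m(\theta_F)=\theta_F$. Applying $\psi^m$ to \eqref{eq:Ganz}, we get
$\bL^mP(\bL^m)\theta_F=0$ for all $m$ prime to $6$.

It remains to see that the elements $P(\bL^m)$ generate the unit ideal of the ring
$\bZ[\bL^{\pm1}][(\bL^j-1)^{-1}\mid j\ge1]$. Otherwise some field would contain an
element $z\ne0$, not a root of unity, with $P(z^m)=0$ for infinitely many $m$. This is
absurd because $P$ is monic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stacks}]
Apply Lemma~\ref{lm:Adams} to $\bfk(Z)/\bfk(B)$. The resulting identity involves
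finitely many varieties and isomorphisms over $\bfk(B)$, so it spreads out over a dense
open subset of $B$. Hence there is a dense open subset $U\subset Z$, on which $G$ acts
freely, such that $\theta=\sum a_H[U/H]$ vanishes in $\KS$.

Put $Y_0=V\times\bP^{14}$ and $n=\dim Z$. By Lemma~\ref{lm:quotients} and resolution of
singularities,
\begin{equation}
 \theta=[Z]-[Y_0]+\sum\epsilon_i[A_i],
\end{equation}
where $\epsilon_i=\pm1$ and $A_i$ is smooth and projective of dimension $d_i<n$. The
involution $\bD$ extends to $\KS$, where $\bL-1$ is invertible. In this ring
\begin{equation}
 0=\frac{\bL\theta-\bL^n\bD\theta}{\bL-1}
  =[Z]-[Y_0]-\sum\epsilon_ib_{n-d_i}[A_i].
\end{equation}
By Lemma~\ref{lm:blowup}, the right hand side is $[X]-[Y]$ for iterated smooth blow-ups
$X$ of $Z$ and $Y$ of $Y_0$.
\end{proof}

\section{The example with infinite fundamental group}

In this section $\bfk=\bC$ and $d=3\cdot5\cdot11$. Let $K$ be the function field of a
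complex curve, so that $\Br K=0$. For a variety $C$ over $K$, we write $\cl{C}$ for the
class of a complex variety with function field $K(C)$. For an elliptic curve $\cE$ over
$K$, let $C_\eta$ be the torsor with class $\eta\in H^1(K,\cE)$.

The birational maps in the next proof come from the spaces of extensions studied in
\cite{FO,Pol}. For torsors of order five, related identities are proved in
\cite{SZ,LS}.

\begin{proposition}\label{pr:genus_one}
If $d\eta=0$ and $a$ is prime to $d$, then $\cl{C_{a\eta}}-\cl{C_\eta}\in J_1$.
\end{proposition}

\begin{proof}
The units $a$ such that $1-a$ is also a unit generate $(\bZ/d)^\times$. Indeed, $-1$ is
one of them, and every unit congruent to $1$ modulo $3$ is a product of two of them. We
may therefore assume that $a\equiv r/(r+1)$, where $r\ge2$ and $r(r+1)$ is prime to $d$.

Put $C=C_{-r\eta}$, so that $\Pic^e_C\simeq C_{-er\eta}$ for every $e$. Since $\Pic^d_C$
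has a rational point and $\Br K=0$, there is a line bundle $L$ of degree $d$ on $C$. For
$\rho\in\{r,r+1\}$, there is a unique stable bundle $V_\rho$ of rank $\rho$ and
determinant $L$ over $\overline K$ \cite{Ati}. It descends to $C$, again because
$\Br K=0$. Consider the spaces of lines
\begin{equation}
 Q_r=\bP H^0(V_{r+1}),\qquad Q_{r+1}=\bP\Ext^1(V_r,\cO_C),
\end{equation}
both isomorphic to $\bP^{d-1}_K$. A geometric point $x$ of $Q_\rho$ defines a sheaf $F_x$
of rank $\rho$ and determinant $L$, namely the cokernel of the section or the middle
term of the extension. These sheaves form a flat family. Let $\Theta_\rho\subset Q_\rho$
be the closed subset where $F_x$ is not a stable bundle. The complements of $\Theta_r$
and $\Theta_{r+1}$ are isomorphic, since both parametrize the exact sequences
\begin{equation}
 0\to\cO_C\to V_{r+1}\to V_r\to0
\end{equation}
up to rescaling the two maps.

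We claim that $\Theta_\rho$ is a prime divisor, stably birational to $\Pic^e_C$ for an
integer $e$ with $e\rho\equiv-1$ modulo $d$. For $\rho=r$ this curve is $C_\eta$, and for
$\rho=r+1$ it is $C_{a\eta}$. The proposition then follows by spreading out over a
complex curve and applying Lemma~\ref{lm:open}. We prove the claim in four steps, of
which the first three take place over $\overline K$.

\emph{Step 1.} Fix a sheaf $F$ of the form $F_x$. Put $H_F=\Hom(V_{r+1},F)$ if $\rho=r$,
and $H_F=H^0(F)$ if $\rho=r+1$. In the first case $\Hom(F,V_{r+1})=0$, since $F$ is a
proper quotient of a simple bundle. In the second case $\Hom(F,\cO_C)$ and
$\Hom(V_r,F)$ vanish, since the extension does not split. Serre duality and
Riemann--Roch give $\dim H_F=d$ in both cases.

Let $H_F^\circ\subset H_F$ be the open subset of surjections in the first case, and of
sections with cokernel a stable bundle of rank $r$ in the second. The group $\Aut F$
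acts freely on $H_F^\circ$; in the second case this follows from $\Hom(V_r,F)=0$. By
comparing determinants, the kernel of such a surjection is $\cO_C$ and the cokernel of
such a section is $V_r$. Hence the orbits correspond bijectively to the points
$y\in Q_\rho$ with $F_y\simeq F$. These points form a locus of dimension
$d-\dim\End F$.

\emph{Step 2.} Write $F=F_1\oplus\dots\oplus F_m$ with $F_i$ indecomposable. By
\cite{Ati}, the indecomposable sheaves of a given rank and degree form a one-parameter
family on which the determinant is finite-to-one. If the rank and the degree are
coprime, they are stable and are classified by their determinants. In particular $F$
is stable if and only if $m=1$. Once the ranks and degrees of the $F_i$ are fixed, $F$
depends on at most $m-1$ parameters. By Step 1, the corresponding locus in $Q_\rho$ has
codimension at least
\begin{equation}\label{eq:codim}
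 \dim\End F-m\ \ge\ \sum_{i<j}|\chi(F_i,F_j)|.
\end{equation}
Suppose that $m\ge2$. Then $\chi(F_i,F)\neq0$ for every $i$, because $\rho$ is prime to
$d$. So the right hand side of \eqref{eq:codim} is positive. It is equal to $1$ only if
$m=2$ and, after reordering, $\chi(F_1,F_2)=1$. In that case the rank $\rho_1$ and the
degree $e$ of $F_1$ satisfy $\rho_1d-e\rho=1$. As $\rho\ge2$, this forces
$0<\rho_1<\rho$ and determines $(\rho_1,e)$. Both $F_1$ and $F_2$ are then stable bundles,
and $\dim\End F=3$.

There are countably many discrete types and $K$ is uncountable. Therefore
$\Theta_\rho\neq Q_\rho$, and every divisorial component of $\Theta_\rho$ has this last
type at its general point.

\emph{Step 3.} Choose a stable bundle $V'$ of rank $\rho$ and degree $d$ with
$\det V'\not\simeq L$. Then $\Ext^*(V',F_x)=0$ if and only if $F_x$ is stable, since a
proper nonzero summand $F_i$ of $F_x$ has $\chi(V',F_i)\ne0$. As $\chi(V',F_x)=0$, the
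set $\Theta_\rho$ is locally the zero locus of a determinant. It is thus of pure
codimension one. If it were empty, the family $(F_x)$ would be
$V_\rho\boxtimes\cO(j)$ for some $j$. But by its construction the family has degree $1$
along $Q_\rho$, and $\rho j=1$ is impossible.

\emph{Step 4.} The subsheaf $F_2$ is the maximal destabilizing subsheaf of
$F_1\oplus F_2$, so $x\mapsto\det F_1$ is a rational map
$\Theta_\rho\dashrightarrow\Pic^e_C$ defined over $K$. Its fibers have dimension $d-3$ by
Step 1, so every component of $\Theta_\rho$ dominates $\Pic^e_C$.

Let $K'$ be the function field of $\Pic^e_C$. The bundles $F_1$ and $F_2$ attached to the
generic point are Galois invariant up to isomorphism. The spaces $\Hom(F_1,V_\rho)$ and
$\Hom(V_\rho,F_2)$ are one-dimensional. Hence $F_1\otimes\Hom(F_1,V_\rho)$ and
$F_2\otimes\Hom(V_\rho,F_2)^\vee$ carry canonical descent data, and $F_1$ and $F_2$ are
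defined over $K'$. By Step 1, the generic fiber is birational to $H_F^\circ/\Aut F$ for
$F=F_1\oplus F_2$. Here $H_F^\circ$ is open in a vector space over $K'$, and torsors under
$\Aut F\simeq\bG_a\rtimes\bG_m^2$ are Zariski locally trivial. The generic fiber is
therefore irreducible and stably rational over $K'$, which proves the claim.
\end{proof}

Let $E$ be a complex elliptic curve with complex multiplication by
$\bZ[\frac{1+\sqrt{-11}}2]$. The endomorphisms
\begin{equation}
 \varpi_3=\tfrac{1+\sqrt{-11}}2,\qquad
 \varpi_5=\tfrac{3+\sqrt{-11}}2,\qquad
 \varpi_{11}=\sqrt{-11}
\end{equation}
have degrees $3$, $5$ and $11$. Put $A_p=\ker\varpi_p$ and
$A=A_3\oplus A_5\oplus A_{11}\simeq\bZ/d$. By the Riemann existence theorem, there is a
connected Galois cover $T\to\bP^1$ with group $A\rtimes\{\pm1\}$ and five branch points:
two with inertia of order $2$, and three points $t_p$ with inertia $A_p$.

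The group $(A\times A)\rtimes\{\pm1\}$ acts faithfully on $E\times T$. The first copy of
$A$ translates $E$, the second acts on $T$, and $-1$ acts on both factors. For a subgroup
$H=H_3\times H_5\times H_{11}$ of $A\times A$, put
\begin{equation}
 S(H)=(E\times T)/(H\rtimes\{\pm1\}).
\end{equation}
Each $H_p$ is one of $0$, $A_p\times0$, $A_p\times A_p$, or a graph
$\{(jy,y)\mid y\in A_p\}$ with $j\in\bF_p$. For $I\subset\{3,5,11\}$, let $S_I$ be the
surface $S(H)$ where $H_p$ is the graph of $1$ for $p\in I$ and the graph of $0$ for
$p\notin I$. Let $S$ be the minimal resolution of $S_{\{3,5,11\}}$.

\begin{proposition}\label{pr:torsion}
The class $\cl{S}-1$ has finite additive order in $\ZSB/J_1$.
\end{proposition}

\begin{proof}
Let $\cE$ be the quadratic twist of $E$ over $\bC(\bP^1)$ by the double cover $T/A$. The
projection $A\rtimes\{\pm1\}\to A$ is a cocycle, whose class
$\xi\in H^1(\bC(\bP^1),\cE)$ is killed by $d$.

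Given $H$, let $I_0$ be the set of $p$ such that $H_p$ is $0$ or $A_p\times0$, and let $I$
be the set of $p$ such that $H_p$ is the graph of a nonzero scalar. The surface $S(H)$
is fibered over the quotient of $T$ by
$(\bigoplus_{p\notin I_0}A_p)\rtimes\{\pm1\}$. Its general fiber is the quotient of $E$
by those $A_p$ for which $A_p\times0\subset H_p$. The product of the corresponding
$\varpi_p$ identifies this quotient with $E$. This identification commutes with $-1$
and multiplies each of the remaining $A_q$ by a unit. So the generic fiber of $S(H)$ is
the base change of a torsor $C_{j\xi}$, where $j$ is nonzero modulo $p$ exactly for
$p\in I$. By Proposition~\ref{pr:genus_one}, the class of $S(H)$ modulo $J_1$ depends
only on $(I_0,I)$.

Write $\{3,5,11\}=\{p,q,s\}$, and let $H_s$ be the graph of $0$ or of $1$. Apply
Proposition~\ref{pr:relation} to $W=E\times T$ and
\begin{equation}
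 \Gamma=(A_p^2\times A_q^2\times H_s)\rtimes\{\pm1\},
\end{equation}
acting by translations and $-1$ on the projective closures of the affine planes $A_p^2$
and $A_q^2$. Each translation orbit of points or of lines contains an element fixed by
$-1$. Hence \eqref{eq:orbits} gives
\begin{equation}
 \sum_{H_p,H_q}c_p(H_p)\,c_q(H_q)\,\cl{S(H_p\times H_q\times H_s)}\in J_1.
\end{equation}
The terms with $H_p=0$ and $H_p=A_p\times0$ cancel modulo $J_1$. The full group $A_p^2$
and the graph of $0$ give the same $(I_0,I)$, and have total coefficient $p-1$. The
nonzero graphs have total coefficient $-(p-1)$. The same holds for $q$, and we obtain
\begin{equation}\label{eq:four_term}
 (p-1)(q-1)\bigl(\cl{S_I}-\cl{S_{I\cup\{p\}}}-\cl{S_{I\cup\{q\}}}
 +\cl{S_{I\cup\{p,q\}}}\bigr)\in J_1
\end{equation}
for $I=\emptyset$ and for $I=\{s\}$.

If $|I|\le1$, then $T/\bigoplus_{p\notin I}A_p$ is a Galois cover of $\bP^1$ with
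branching orders $(2,2)$ or $(2,2,p)$, and so has genus $0$. The projection from $S_I$ to
$E/((\bigoplus_{p\in I}A_p)\rtimes\{\pm1\})\simeq\bP^1$ has this curve as its general
fiber, so $S_I$ is rational. Now \eqref{eq:four_term} with $I=\emptyset$ shows that
$\cl{S_{\{p,q\}}}-1$ is torsion modulo $J_1$ for each pair $p,q$. The case $I=\{s\}$ then
proves the proposition.
\end{proof}

The last ingredient is a version of the classical fact that torsion elements of a
$\lambda$-ring are nilpotent.

\begin{lemma}\label{lm:nilpotent}
If $u\in\ZSB/J$ has finite additive order, then $(1+u)^k=1$ for some $k\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:sigma}, if $\alpha$ is divisible by $\bL$, or is killed by a power of $\bL$,
then the same is true of every coefficient of $\sigma_t(\alpha)-1$. Hence $\sigma_t$
descends to $\ZSB/J$. If $nu=0$ with $n\ge1$, then $\sigma_t(u)=1+ut+\cdots$ is an $n$-th
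root of unity. A root of unity in the ring of power series over a domain is constant.
So $u$ lies in every prime ideal, and $u^m=0$ for some $m$. For $k=n\cdot m!$, the
binomial coefficients $\binom ki$ with $0<i<m$ are divisible by $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pi1}]
By Proposition~\ref{pr:torsion} and Lemma~\ref{lm:nilpotent}, we have
$\cl{S^k}-1\in J$ for some $k\ge1$. Proposition~\ref{pr:realization} gives L-equivalent
smooth projective varieties $X$ and $Y$, birational to $S^k\times\bP^{N-2k}$ and $\bP^N$
respectively. In particular $\pi_1(X)\simeq\pi_1(S)^k$.

The morphism $S\to\bP^1$ has connected fibers. Its fiber over $t_p$ has multiplicity
$p$, because the inertia group $A_p$ acts freely on $E$. Hence $\pi_1(S)$ surjects onto
the orbifold fundamental group of $\bP^1$ with three points of orders $3$, $5$ and $11$.
This is the group in the statement, and it is infinite since
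$\frac13+\frac15+\frac1{11}<1$.
\end{proof}

\end{document}
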